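\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,stmaryrd}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Pin}{\operatorname{Pin}}
\newcommand{\Spinc}{\operatorname{Spin}^c}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\GG}{\mathrm{G}}
\newcommand{\Sm}{\operatorname{Sm}}
\newcommand{\Th}{\operatorname{Th}}
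\newcommand{\ind}{\operatorname{ind}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}

\title[Failure of Morlet's theorem in dimension four]{Rigidity of the quaternionic Dirac index and failure of Morlet's theorem in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Morlet's map $B\Diff_\partial(D^4)\to\Omega^4_0(\Top(4)/\OO(4))$, whose analogue in every other dimension is a weak equivalence, is not an isomorphism on $\pi_{8k-1}$ for any $k\geq1$.
The obstruction is a rigidity theorem for the quaternionic Dirac index of a smooth family of $4$-manifolds with $b_+=0$.
It follows that $\Top(4)/\PL(4)$ has infinitely many non-zero homotopy groups, and that there are topological $S^4$-bundles without PL structure over arbitrarily highly connected finite complexes.
We also show that smoothing theory fails in infinitely many degrees for $S^4$ and for all connected sums of copies of $\CP^2$.
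\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Outside dimension $4$, the difference between diffeomorphisms and homeomorphisms is a matter of bundle theory: smoothing a family of manifolds amounts to putting a vector bundle structure on its vertical tangent microbundle.
Gauge theory has shown that this principle is false for many $4$-manifolds with indefinite intersection form.
To our knowledge it has remained open whether it is already false locally, that is, for the $4$-disc.
In this paper we show that it is, in infinitely many degrees.

We first fix notation.
Let $M$ be a compact smooth $n$-manifold, and let $\Top(n)$ be the group of homeomorphisms of $\R^n$ fixing the origin.
Write
\[
\Sm(M)=\Homeo_\partial(M)\sslash\Diff_\partial(M)
\]
for the homotopy fiber of $B\Diff_\partial(M)\to B\Homeo_\partial(M)$.
Let $\Gamma(M)$ be the space of vector bundle structures on the tangent microbundle of $M$ which are standard on $\partial M$.
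This is a space of sections of a bundle with fiber $\Top(n)/\OO(n)$.
Passing to tangent bundles defines a map
\[
s_M\colon\Sm(M)\to\Gamma(M).
\]
For $n\neq4$, the main theorem of smoothing theory \cite{Morlet,BL,KS} says that $s_M$ is a weak equivalence onto a union of components.
For the disc, the Alexander trick turns $s_M$ into \emph{Morlet's map}
\begin{equation}\label{eq:morlet}
B\Diff_\partial(D^n)\to\Omega^n_0(\Top(n)/\OO(n)),
\end{equation}
which is therefore a weak equivalence for $n\neq4$.
Our main result settles the remaining dimension.

\begin{Theorem}[Theorem~\ref{thm:main}]\label{intro:main}
For every $k\geq1$, the homomorphism
\[
\pi_{8k-1}(B\Diff_\partial(D^4))\to\pi_{8k+3}(\Top(4)/\OO(4))
\]
induced by Morlet's map is not an isomorphism.
More precisely, the target contains an element of order two which is not the image of any element of finite order.
\end{Theorem}

The input from gauge theory is the following rigidity theorem.

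\begin{Theorem}[See Theorem~\ref{thm:rigidity}]\label{intro:rigidity}
Let $X\to B$ be a smooth family of closed $4$-manifolds with $b_2=0$ over a finite complex, equipped with a fiberwise spin structure.
Then the index of the family of Dirac operators is zero in $KSp(B)$.
\end{Theorem}

Let $P^m=S^{m-1}\cup_2e^m$ denote the mod $2$ Moore space.
We construct a map $P^{8k}\to\Omega^4_0(\Top(4)/\OO(4))$ such that any smooth family realizing it would have non-zero index in $\widetilde{KSp}(P^{8k})=\Z/2$.
This class vanishes in complex $K$-theory, so the quaternionic structure in Theorem~\ref{intro:rigidity} is essential.
The map comes from the element of order two in $\pi_3(\Top(4))$, which reflects Rokhlin's theorem.
That element has too low a degree to survive in a fourfold loop space, and we move it to degree $8k+3$ by Adams periodicity.

\begin{Remark}
The proof shows that Morlet's map is not surjective on $\pi_{8k}(-;\Z/2)=[P^{8k},-]$.
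On $\pi_{8k-1}$, either it is not surjective or its kernel contains an element of infinite order.
We do not determine which of these occurs.
\end{Remark}

Our first application concerns PL structures.
The space $\Top(n)/\PL(n)$ is contractible for $n\leq3$, and Kirby and Siebenmann \cite{KS} proved that it is a $K(\Z/2,3)$ for $n\geq5$.
Thus, for $n\neq 4$, a topological bundle over a $4$-connected complex whose fiber is $\R^n$ or a closed PL $n$-manifold always has a PL structure.
Both statements fail for $n=4$.

\begin{Theorem}[Theorem~\ref{thm:PL}]
Let $k\geq1$.
\begin{enumerate}
\item The map $\pi_{8k+3}(\PL(4))\to\pi_{8k+3}(\Top(4))$ is not an isomorphism.
In particular, $\Top(4)/\PL(4)$ has infinitely many non-zero homotopy groups.
\item Over the $(8k+3)$-connected complex $P^{8k+5}$ there are a topological $\R^4$-bundle and a topological $S^4$-bundle which admit no PL structure.
\end{enumerate}
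\end{Theorem}

The second application is to other $4$-manifolds.
By the theorems of Donaldson and Freedman, the next result covers every homeomorphism type of closed simply connected smooth $4$-manifolds with definite intersection form.

\begin{Theorem}[Theorems~\ref{thm:main} and \ref{thm:definite}]
Let $N$ be a closed spin $4$-manifold with $b_2(N)=0$, for example $S^4$ or $S^1\times S^3$, and let $k\geq1$.
\begin{enumerate}
\item If $M$ is $N$ or a compact connected codimension $0$ submanifold of $N$, then $s_M$ is not an isomorphism on $\pi_{8k-1}$.
\item If $M=N\#n\CP^2$, then the relative homotopy group $\pi_i(\Gamma(M),\Sm(M))$ of $s_M$ is non-zero for some $i$ with $8k-1\leq i\leq8k+2$.
\end{enumerate}
\end{Theorem}

The third application concerns exotic spheres.
Crowley, Schick and Steimle \cite{CSS} showed that, in every dimension $8k+1$ and $8k+2$ with $k\geq1$, some homotopy sphere with non-zero $\alpha$-invariant comes from a homotopy group of $\Diff_\partial(D^6)$.
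This cannot happen for the $4$-disc.

\begin{Corollary}[Corollary~\ref{cor:alpha}]
The $\alpha$-invariant vanishes on the image of the Gromoll map $\pi_i(\Diff_\partial(D^4))\to\Theta_{i+5}$ for every $i\geq0$.
\end{Corollary}

We now compare these results with earlier work.
Gauge theory for families was first applied to diffeomorphism groups by Ruberman \cite{Rub}.
Our starting point is the paper of Kato, Konno and Nakamura \cite{KKN}, who used a rigidity property of the $\Pin(2)$-equivariant monopole map to find non-smoothable families with fiber homeomorphic to $K3\#nS^2\times S^2$.
Their argument needs the quaternionic index to be trivial, and the torsion in $KSp$ is what limits the dimension of their base spaces.
In the present paper, torsion in $KSp$ is the obstruction.
Baraglia \cite{Bar1} extended their results to a large class of indefinite $4$-manifolds.
Konno and Lin \cite{KL} showed that, in any given positive degree, smoothing theory fails homologically for a closed simply connected $4$-manifold after suitably many connected sums with $S^2\times S^2$.

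For the disc, Watanabe \cite{Wat} proved that $B\Diff_\partial(D^4)$ is rationally non-trivial.
Lin and Xie \cite{LX} showed that Watanabe's classes remain non-zero under \eqref{eq:morlet}, and deduced that $\Diff_\partial(M)\to\Homeo_\partial(M)$ is never a weak equivalence for a compact orientable $4$-manifold.
Those phenomena are thus consistent with smoothing theory.
Earlier, Randall \cite{Ran} had shown that $\Homeo(S^4)$ is not homotopy equivalent to a finite complex.
Recently Kang, Park and Taniguchi \cite{KPT} detected an exotic diffeomorphism of $S^4$ with the $\Pin(2)$-equivariant families Bauer--Furuta invariant.
These theorems show that both sides of \eqref{eq:morlet} are non-trivial for $n=4$, but do not decide whether the map is an equivalence.

\begin{Remark}
Two ideas in the proof are borrowed.
Comparing $K$-theoretic Euler classes along the monopole map is due to Furuta \cite{Fur} and Bauer--Furuta \cite{BF}.
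Baraglia \cite{Bar1,Bar2} used such comparisons, in cohomology and in complex $K$-theory, to constrain the index of a family, and Theorem~\ref{thm:rigidity} is a quaternionic refinement of this for $b_+=0$.
Propagating a $2$-torsion class by Toda brackets and detecting the result in $KO$-theory is the method of \cite{CS,CSS}, where it is applied to exotic spheres and discs of dimension at least $6$.
\end{Remark}

The paper is organized as follows.
Section~\ref{sec:SW} extracts an equivariant map of sphere bundles from the Seiberg--Witten equations.
Section~\ref{sec:formal} defines an index for formally smooth families and states two topological propositions.
Section~\ref{sec:main} proves the rigidity theorem and Theorem~\ref{intro:main}, and Section~\ref{sec:app} gives the applications.
The two propositions are proved in Sections~\ref{sec:index} and \ref{sec:bundles}, which use no gauge theory.

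\section{Families of Seiberg--Witten equations}\label{sec:SW}

\subsection{Families with $j$-action}

Let $B$ be a connected finite CW complex with a cellular involution $\iota$ which is either trivial or free.
Free involutions are needed only for Theorem~\ref{thm:definite}.
For all other applications the reader may take $\iota$ to be trivial.

A \emph{Real} (resp.\ \emph{Quaternionic}) bundle over a space with involution is a complex vector bundle with an anti-linear lift $j$ of the involution satisfying $j^2=1$ (resp.\ $j^2=-1$).
The Grothendieck groups are denoted by $KR$ and $KQ$ \cite{At1,Dup}.
The tensor product makes $KR\oplus KQ$ a $\Z/2$-graded commutative ring.
For the trivial involution, $KR=KO$ and $KQ=KSp$.

A \emph{smooth family} is a bundle $\pi\colon X\to B$ whose fiber is a closed connected oriented $4$-manifold $M$ and whose structure group is $\Diff^+(M)$.
If $\iota$ is free, we require the family to be pulled back from $B/\iota$, so that $\iota$ lifts to $X$.
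If $\iota$ is trivial, it acts trivially on $X$.
Metrics and similar data are always taken to be invariant.

\begin{Definition}
Let $T\to X$ be an oriented Euclidean vector bundle of rank $4$, pulled back from $X/\iota$.
A \emph{Quaternionic $\Spinc$ structure} on $T$ is a $\Spinc$ structure, with spinor bundles $S^\pm$ and Clifford multiplication $\rho$, together with isometric Quaternionic structures $j$ on $S^\pm$ such that $j\rho(v)=\rho(\iota v)j$ for all $v\in T$.
\end{Definition}

When $\iota$ is trivial, this is the same as a spin structure.

Suppose that the vertical tangent bundle $T(X/B)$ has a Quaternionic $\Spinc$ structure.
By averaging, choose a $j$-invariant family $A_0$ of unitary connections on $\det S^+$.
The Dirac operators $D=D_{A_0}$ commute with $j$ and define a class
\[
\ind D\in KQ(B)
\]
of complex rank $(c_1(S^+)^2-\sign(M))/8$.
The Seiberg--Witten equations for an imaginary $1$-form $a$ and a positive spinor $\phi$ on a fiber are
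\begin{equation}\label{eq:SW}
D\phi+\tfrac12\rho(a)\phi=0,\qquad F_{A_0}^++d^+a=q(\phi),
\end{equation}
where $q(\phi)$ is the imaginary self-dual form corresponding to the trace-free part of $\phi\otimes\phi^*$.
They are equivariant under $G=\Pin(2)=S^1\cup jS^1$.
Here $S^1$ acts on spinors by scalars, and $j$ acts on $B$ by $\iota$, on spinors by the Quaternionic structure, and on imaginary forms by $-\iota^*$.

\subsection{Finite dimensional approximation}

A Quaternionic bundle $V\to B$ is a $G$-space in the same way, and so is its sphere bundle $S(V)$.
When $b_+=0$, the approximation of \cite{Fur,BF} takes a simple form.

\begin{Proposition}\label{prop:approx}
If $b_+(M)=0$, there are Quaternionic bundles $V,W$ over $B$ with $\ind D=[V]-[W]$ and a $G$-map $S(V)\to S(W)$ over $B$.
\end{Proposition}

\begin{proof}
Let $\mathcal V$ and $\mathcal W$ be the Hilbert bundles with fibers $L^2_4(S^+)$ and $L^2_3(S^-)$.
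Since $b_+(M)=0$, the operator $d^+$ maps the coexact $1$-forms isomorphically onto the self-dual $2$-forms.
Hence for each $\phi\in\mathcal V$ the second equation of \eqref{eq:SW} has a unique coexact solution $a(\phi)$, of class $L^2_5$.
Define a $G$-map $\mu\colon\mathcal V\to\mathcal W$ over $B$ by
\[
\mu=D+c,\qquad c(\phi)=\tfrac12\rho(a(\phi))\phi.
\]
The map $c$ sends bounded sets to bounded sets of $L^2_4(S^-)$, and these are relatively compact in $\mathcal W$.

A zero of $\mu$ is a solution of \eqref{eq:SW} with $a$ coexact.
The usual a priori estimates \cite[Chapter~5]{Mor}, \cite[Proposition~3.1]{BF} apply, uniformly over the compact space $B$.
The Weitzenb\"ock formula bounds $\phi$ in $C^0$, the second equation then bounds $a$ in $L^p_1$ for all $p$, and elliptic bootstrapping bounds $\phi$ in $L^2_4$.
No condition on $b_1(M)$ is needed, because $a$ has no harmonic part.
Thus $\mu$ has no zero on the sphere bundle $\Sigma\subset\mathcal V$ of some large radius.
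As $D$ is Fredholm and $c$ is compact, $\mu|_\Sigma$ is proper.
So $\|\mu\|\geq\delta$ on $\Sigma$ for some $\delta>0$.

By Kuiper's theorem, $\mathcal W$ is isomorphic to $B\times\ell^2(\HH)$ as a Quaternionic Hilbert bundle.
For large $m$, the subbundle $W=B\times\HH^m$ is transverse to $D$, and the orthogonal projection $p_W$ satisfies $\|(1-p_W)c\|<\delta$ on $\Sigma$.
Put $V=D^{-1}(W)$, so that $\ind D=[V]-[W]$.
On $\Sigma\cap V$ we have $\mu-p_W\mu=(1-p_W)c$, so $p_W\mu$ has no zero there.
Normalizing $p_W\mu$ gives the required map.
\end{proof}

\section{Formally smooth families}\label{sec:formal}

\subsection{Linear structures}

Let $X\to B$ be a topological bundle whose fiber is a closed $4$-manifold $M$.
Its vertical tangent microbundle $\tau(X/B)$ is
\[
X\xrightarrow{\ \Delta\ }X\times_BX\xrightarrow{\ \mathrm{pr}_1\ }X.
\]
A \emph{linear structure} on $X$ is a pair $(T,e)$ consisting of a vector bundle $T\to X$ and a microbundle isomorphism $e\colon T\to\tau(X/B)$.
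A bundle with a linear structure is called \emph{formally smooth}.
Two linear structures are \emph{concordant} if they are the ends of a linear structure on $X\times[0,1]\to B\times[0,1]$.
A smooth family has the linear structure $(T(X/B),\exp)$.
In the presence of an involution, all these data are understood to be pulled back from $B/\iota$.

Formally smooth bundles have a classifying space $\mathcal M^{fs}(M)$, and there are forgetful maps
\begin{equation}\label{eq:fs}
B\Diff(M)\to\mathcal M^{fs}(M)\to B\Homeo(M);
\end{equation}
see \cite{KL,LX}.
The map $s_M$ is the induced map of homotopy fibers over $B\Homeo(M)$.
Thus a map $B\to\Gamma(M)$ gives a linear structure on $B\times M$, a map $B\to\Sm(M)$ gives $B\times M$ a second structure of a smooth family, and $s_M$ sends such a structure to its linear structure.
Both spaces are based at the given smooth structure of $M$.

If $M$ is a compact codimension $0$ submanifold of $N$, extension by the standard structure gives maps $\Sm(M)\to\Sm(N)$ and $\Gamma(M)\to\Gamma(N)$ compatible with $s_M$ and $s_N$.

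\subsection{The formal index}

Let $\pi\colon X\to B$ be a smooth family with a Quaternionic $\Spinc$ structure and Dirac operators $D_0$.
Twisting $D_0$ by vector bundles defines push-forward maps
\[
\pi_!\colon KR(X)\to KQ(B),\qquad \pi_!\colon KQ(X)\to KR(B),
\]
with $\pi_!(1)=\ind D_0$.

A Quaternionic $\Spinc$ structure on a vector bundle $T\to X$ has a Thom class $u_T\in KQ(T,T\setminus0)$, given by Clifford multiplication between the conjugate spinor bundles $\bar S^+$ and $\bar S^-$.
We fix its sign by requiring that the Dirac operator of $S^4=\R^4\cup\{\infty\}$, twisted by $u_{\R^4}$, have index $1$.
Multiplication by $u_T$ is an isomorphism $KR(X)\to KQ(T,T\setminus0)$.
For trivial $\iota$ this is the Thom isomorphism of \cite{ABS}, with $KSp=KO^4$.
For free $\iota$ it follows from the complex Thom isomorphism by a Mayer--Vietoris argument.

Now let $(T,e)$ be any linear structure on $X$.
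Orient $T$ by means of $e$, and suppose that $T$ has a Quaternionic $\Spinc$ structure.
By excision we obtain a class
\[
U(T,e)=e_*u_T\in KQ(X\times_BX,\ X\times_BX\setminus\Delta),
\]
which freely generates this group as a $KR(X)$-module via $\mathrm{pr}_1$.
Let $U_0$ be the corresponding class for $(T(X/B),\exp)$.

\begin{Definition}
Let $\varepsilon\in KR(X)$ be the unique class with $U_0=\varepsilon\cdot U(T,e)$.
The \emph{formal index} of $(T,e)$ is
\[
I(T,e)=\pi_!(\varepsilon)\in KQ(B).
\]
\end{Definition}

The formal index is natural in $B$.
It is invariant under concordance, provided that the Quaternionic $\Spinc$ structure is transported along the concordance.

\subsection{Twisting in a disc}\label{subsec:twist}

Let $P$ be a based finite complex with trivial involution, and let $f\colon P\wedge S^4\to\Top(4)$ be a based map.
Regard $f$ as an automorphism of the trivial $\R^4$-bundle over $P\wedge S^4$, and let $u$ be the standard $KSp$-Thom class of that bundle.
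Define
\[
\deg f\in1+\widetilde{KO}(P\wedge S^4)\qquad\text{by}\qquad f^*u=(\deg f)\,u.
\]
By Bott periodicity there is a unique class $x(f)\in\widetilde{KSp}(P)$ such that
\begin{equation}\label{eq:x}
\deg f=1+x(f)\cdot u_{\R^4},
\end{equation}
where $u_{\R^4}$ is viewed as the generator of $\widetilde{KSp}(S^4)$.

Suppose that the smooth family $X$ contains a product subfamily $B\times D^4$ on which the Quaternionic $\Spinc$ structure is pulled back from the spin structure of $D^4$.
Let $p\colon B\to P$ be an $\iota$-invariant map.
Composing $f$ with $B\times D^4\to P\wedge(D^4/\partial D^4)$ gives a microbundle automorphism of $T(X/B)$ over $B\times D^4$.
Extend it by the identity, and denote the result again by $f$.
We call $(T(X/B),\exp\circ f)$ the linear structure \emph{twisted by $f$}.

For $B=P$ and $X=P\times M$, the twisted structure is classified by
\begin{equation}\label{eq:theta}
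\theta(f)\colon P\to\Omega^4\Top(4)\to\Omega^4(\Top(4)/\OO(4))=\Gamma(D^4)\to\Gamma(M),
\end{equation}
where the first map is adjoint to $f$.
This formula defines $\theta(f)$ also when $M$ has boundary.

The following two propositions are proved in Sections~\ref{sec:index} and \ref{sec:bundles}.

\begin{Proposition}\label{prop:index}
The formal index has the following properties.
\begin{enumerate}
\item If $(T,e)$ comes from a second structure of a smooth family on $X$, with Dirac operators $D_1$, then $I(T,e)=\ind D_1$.
\item If $(T,e)$ is the linear structure twisted by $f$, then $I(T,e)=\ind D_0+p^*x(f)$.
\item If $\iota$ is trivial, then $I(T,e)-\ind D_0$ has finite order for every $(T,e)$.
\end{enumerate}
\end{Proposition}

\begin{Proposition}\label{prop:fk}
For every $k\geq1$ there is a based map
\[
f_k\colon P^{8k}\wedge S^4=P^{8k+4}\to\Top(4)
\]
such that $x(f_k)$ is the non-zero element of $\widetilde{KSp}(P^{8k})=\Z/2$.
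\end{Proposition}

\section{Main results}\label{sec:main}

We first prove the rigidity theorem, and then combine it with the two propositions above.

\begin{Theorem}\label{thm:rigidity}
Let $X\to B$ be a smooth family with fiber $M$, equipped with a Quaternionic $\Spinc$ structure.
If $b_+(M)=0$ and $\ind D$ has rank zero, then $\ind D=0$ in $KQ(B)$.
\end{Theorem}

The proof uses a version of equivariant $K$-theory in which $j$ acts anti-linearly.
For a compact $G$-space $Y$, let $\mathcal K(Y)$ be the Grothendieck ring of complex vector bundles over $Y$ with a lift of the $G$-action for which $S^1$ acts linearly and $j$ acts anti-linearly.
This is Atiyah's group $KR_G(Y\times\{\pm1\})$.
Here $G$ acts on $\{\pm1\}$ through $G/S^1$, the Real involution changes the sign of the second factor, and $G$ has the trivial involution.
In particular, the Thom isomorphism of \cite{At2} holds in $\mathcal K$ for every bundle of this kind.

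The circle acts trivially on $B$, so such a bundle over $B$ splits into weight spaces.
Since $j$ is anti-linear and $zj=j\bar z$ for $z\in S^1$, each weight space is preserved by $j$.
On the space of weight $i$ we have $j^2=(-1)^i$.
Recording the weight by a variable $t$, we obtain an isomorphism of rings
\begin{equation}\label{eq:weights}
\mathcal K(B)\cong\bigoplus_{i\text{ even}}KR(B)\,t^i\ \oplus\ \bigoplus_{i\text{ odd}}KQ(B)\,t^i.
\end{equation}
A Quaternionic bundle $V$ of complex rank $m$ has weight one, and its Euler class is
\[
\lambda(V)=\sum_{i=0}^m(-1)^i[\Lambda^iV]\,t^i=1-[V]\,t+\cdots.
\]

\begin{Lemma}\label{lem:euler}
Let $y=\sum_{i=a}^by_it^i\in\mathcal K(B)$, with $y_a\neq0$ and $y_b\neq0$, and suppose that $y$ pulls back to zero in $\mathcal K(S(V))$.
Then $b-a\geq m$.
If equality holds, then $y=y_at^a\lambda(V)$.
\end{Lemma}

\begin{proof}
The Thom isomorphism gives an exact sequence
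\begin{equation}\label{eq:gysin}
\mathcal K(B)\xrightarrow{\ \lambda(V)\ }\mathcal K(B)\to\mathcal K(S(V)).
\end{equation}
Hence $y=d\cdot\lambda(V)$, where $d=\sum_{i=r}^sd_it^i$ with $d_r\neq0$ and $d_s\neq0$.
The lowest coefficient of $\lambda(V)$ is $1$.
The highest is, up to sign, the class of a line bundle, and so it is invertible.
Therefore $a=r$, $y_a=d_r$ and $b=s+m$.
Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
Take $V$ and $W$ as in Proposition~\ref{prop:approx}.
They have the same rank $m$.
By \eqref{eq:gysin} for $W$, the class $\lambda(W)$ vanishes on $S(W)$.
Since there is a $G$-map $S(V)\to S(W)$ over $B$, it also vanishes on $S(V)$.
Its lowest term is $1$ and its highest term has degree $m$, so Lemma~\ref{lem:euler} gives $\lambda(W)=\lambda(V)$.
Comparing the coefficients of $t$, we obtain $[W]=[V]$ in $KQ(B)$.
\end{proof}

Theorem~\ref{intro:main} is the case $M=D^4$, $N=S^4$ of the next theorem.

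\begin{Theorem}\label{thm:main}
Let $N$ be a closed connected spin $4$-manifold with $b_2(N)=0$, and let $M$ be $N$ or a compact connected codimension $0$ submanifold of $N$.
For $k\geq1$, let $\theta_k\in\pi_{8k-1}(\Gamma(M))$ be the restriction of $\theta(f_k)\colon P^{8k}\to\Gamma(M)$ to the bottom cell.
Then $\theta_k$ has order two, and it is not the image of an element of finite order of $\pi_{8k-1}(\Sm(M))$.
In particular, $\theta(f_k)$ does not lift to $\Sm(M)$, and $s_M$ is not an isomorphism on $\pi_{8k-1}$.
\end{Theorem}

\begin{proof}
We have $2\theta_k=0$ because $\theta_k$ extends over $P^{8k}$.
So all the assertions follow once we show that $\theta_k$ is not the image of an element of finite order.
By naturality under $M\subset N$, we may assume $M=N$.

Let $B$ be a based $2$-connected finite complex with trivial involution.
A based map $g\colon B\to\Gamma(N)$ gives a linear structure $(T,e)$ on $B\times N$ which is standard over the base point.
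Since $H^i(B\times N,N;\Z/2)=0$ for $i\leq2$, the spin structure of $N$ extends uniquely to $T$.
Write $I(g)$ for the formal index, taken with respect to the product family.
The product family has $\ind D_0=0$, because $\sign(N)=0$.
Thus $I(g)$ lies in $\widetilde{KSp}(B)$.
It depends only on the based homotopy class of $g$, and is natural in $B$.
We record three facts.
\begin{itemize}
\item[(a)] If $g$ lifts to $\Sm(N)$, then $I(g)=0$.
This follows from Proposition~\ref{prop:index}(1) and Theorem~\ref{thm:rigidity}.
\item[(b)] $I(\theta(f_k))=x(f_k)$, by Proposition~\ref{prop:index}(2).
\item[(c)] If $B=S^{8k}$, then $I(g)=0$.
This follows from Proposition~\ref{prop:index}(3), since $\widetilde{KSp}(S^{8k})=\Z$.
\end{itemize}

Suppose that $y\in\pi_{8k-1}(\Sm(N))$ maps to $\theta_k$, and that $2my=0$ for some $m\geq1$.
Put $Q=S^{8k-1}\cup_{2m}e^{8k}$, and extend $y$ to a map $\bar y\colon Q\to\Sm(N)$.
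Let $r\colon Q\to P^{8k}$ be a map which is the identity on $S^{8k-1}$ and has degree $m$ on the top cell.
The maps $s_N\circ\bar y$ and $\theta(f_k)\circ r$ are homotopic on $S^{8k-1}$.
Hence, for some $\gamma\in\pi_{8k}(\Gamma(N))$, the map $s_N\circ\bar y$ is homotopic to
\[
Q\to Q\vee S^{8k}\xrightarrow{\ (\theta(f_k)\circ r)\vee\gamma\ }\Gamma(N),
\]
where the first map pinches a sphere off the top cell.
Naturality and (a)--(c) now give
\[
0=I(s_N\circ\bar y)=r^*x(f_k).
\]
On the other hand, $\widetilde{KSp}(S^{8k-1})=0$.
So $\widetilde{KSp}(Q)=\Z/2m$ and $\widetilde{KSp}(P^{8k})=\Z/2$ are both generated by the pull-back of a generator of $\widetilde{KSp}(S^{8k})$.
By Proposition~\ref{prop:fk}, $r^*x(f_k)=m\neq0$ in $\Z/2m$.
This contradiction proves the theorem.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Bundles without PL structure}

The PL version of Morlet's theorem holds with no restriction on the dimension \cite[Theorem~4.4]{BL}.
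That is, \eqref{eq:morlet} factors as
\begin{equation}\label{eq:PLmorlet}
B\Diff_\partial(D^4)\xrightarrow{\ \simeq\ }\Omega^4_0(\PL(4)/\OO(4))\to\Omega^4_0(\Top(4)/\OO(4)),
\end{equation}
where the first map is a weak equivalence and the second is the forgetful map.
Let $\xi_k$ be the topological $\R^4$-bundle over $P^{8k+5}=\Sigma P^{8k+4}$ with clutching function $f_k$.

\begin{Theorem}\label{thm:PL}
Let $k\geq1$.
\begin{enumerate}
\item The map $\pi_{8k+3}(\PL(4))\to\pi_{8k+3}(\Top(4))$ is not an isomorphism.
Hence $\pi_i(\Top(4)/\PL(4))\neq0$ for $i=8k+3$ or $i=8k+4$.
\item Neither $\xi_k$ nor its fiberwise one-point compactification admits the structure of a PL bundle.
\end{enumerate}
\end{Theorem}

\begin{proof}
Let $z_k\in\pi_{8k+3}(\Top(4))$ be the restriction of $f_k$ to the bottom cell.
Then $2z_k=0$, and $z_k$ maps to $\theta_k\in\pi_{8k+3}(\Top(4)/\OO(4))$.
Suppose that $z_k$ were the image of an element of finite order of $\pi_{8k+3}(\PL(4))$.
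Projecting this element to $\PL(4)/\OO(4)$ and using \eqref{eq:PLmorlet}, we would obtain an element of finite order of $\pi_{8k-1}(B\Diff_\partial(D^4))$ mapping to $\theta_k$.
Theorem~\ref{thm:main} excludes this, and (1) follows.

A PL structure on $\xi_k$ would lift $f_k$, up to homotopy, to a map $P^{8k+4}\to\PL(4)$.
Its restriction to the bottom cell would be a lift of $z_k$ annihilated by $2$, which we have just excluded.
Finally, $\xi_k$ is the restriction to the zero section of the vertical tangent microbundle of its compactification.
So a PL structure on the compactification would give one on $\xi_k$.
\end{proof}

\begin{Remark}
The bundle $\xi_k\oplus\R$ does have a PL structure, since $\Top(5)/\PL(5)\simeq K(\Z/2,3)$ and $H^4(P^{8k+5};\Z/2)=0$.
\end{Remark}

\subsection{Definite $4$-manifolds}

A non-spin $4$-manifold has no $j$-action, and the class $x(f_k)$ is invisible in complex $K$-theory.
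We recover the $j$-action by letting the manifold vary over $\RP^2$.

Let $N$ be as in Theorem~\ref{thm:main}.
The map $s_M$ does not depend on orientations, so we may work with $M=N\#n\overline{\CP}{}^2$, which has $b_+(M)=0$.
Give $S^2$ the antipodal involution.

\begin{Lemma}\label{lem:blowup}
There is a smooth bundle $Z\to\RP^2$ with fiber $M$, containing a product subbundle $\RP^2\times D^4$, whose pull-back to $S^2$ has a Quaternionic $\Spinc$ structure with index of rank zero.
On $S^2\times D^4$ this structure is pulled back from the spin structure of $D^4$.
\end{Lemma}

\begin{proof}
Choose $n$ disjoint oriented coordinate balls in $N$, a disc $D^4$ disjoint from them, and a metric which is Euclidean on the balls.
Identify $S^2$ with the space of orthogonal complex structures $J$ on $\R^4$ inducing the standard orientation.
The involution is then $J\mapsto-J$.
Let $Z_J$ be obtained from $N$ by blowing up the centers of the balls with respect to $J$.
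Since $J$ and $-J$ have the same complex lines, $Z_J=Z_{-J}$.
This defines $Z\to\RP^2$.
On the blown-up balls, choose $J$-Hermitian metrics which are the same for $J$ and $-J$, and which are Euclidean outside a small neighborhood of the exceptional spheres.

Let $S$ be the spinor module of $\R^4$.
Let $L_J$ be the complex line of Clifford module maps $\Lambda^{0,*}_J\to S$, so that $\Lambda^{0,*}_J\otimes L_J=S$.
Complex conjugation of forms is an anti-linear map $\kappa\colon\Lambda^{0,*}_J\to\Lambda^{0,*}_{-J}$ which commutes with Clifford multiplication by real vectors.
The formula $h\mapsto j\circ h\circ\kappa$ makes $L$ a Quaternionic line bundle over $S^2$.

On each blown-up ball of $Z_J$, take the spinor bundle $\Lambda^{0,*}\otimes L_J$, where the forms are those of the complex blow-up.
Give it the tensor product of $\kappa$ and the Quaternionic structure of $L$.
Where the metric is Euclidean, this is the spinor bundle of $N$ with its usual $j$.
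So the pieces glue to a Quaternionic $\Spinc$ structure.
On a fiber, $c_1(S^+)$ takes the value $\pm1$ on each exceptional sphere, and these spheres span $H_2(M;\Q)$.
Thus $c_1(S^+)^2=-n=\sign(M)$.
\end{proof}

\begin{Theorem}\label{thm:definite}
For every $k\geq1$, the group $\pi_i(\Gamma(M),\Sm(M))$ is non-zero for some $i$ with $8k-1\leq i\leq8k+2$.
\end{Theorem}

\begin{proof}
Suppose that these four groups vanish.
By \eqref{eq:fs}, they are also the relative homotopy groups of $B\Diff(M)\to\mathcal M^{fs}(M)$, which we regard as an inclusion.

Put $P=P^{8k}$, and twist the linear structure of $Z\times P\to\RP^2\times P$ by $f_k$ in the product disc bundle.
Over $\RP^2\times\{*\}$ nothing is changed, so we obtain a map of pairs
\[
(\RP^2\times P,\ \RP^2\times\{*\})\to(\mathcal M^{fs}(M),\ B\Diff(M)).
\]
The relative cells have dimensions between $8k-1$ and $8k+2$, so this map can be deformed into $B\Diff(M)$.
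Hence the topological bundle $Z\times P$ has a second smooth structure whose linear structure is concordant to the twisted one.

Pull everything back to $B=S^2\times P$, and transport the Quaternionic $\Spinc$ structure of Lemma~\ref{lem:blowup} along the concordance.
Let $p\colon B\to P$ be the projection.
Proposition~\ref{prop:index}(1) and (2) give
\[
\ind D_1=\ind D_0+p^*x(f_k)\quad\text{in }KQ(B).
\]
Both indices have rank zero, so both vanish by Theorem~\ref{thm:rigidity}.
Thus $p^*x(f_k)=0$.

The Hopf map $S(\HH)\to S(\HH)/S^1=S^2$ is a $G$-map, with $j$ acting antipodally on $S^2$.
Therefore the monomial $x(f_k)\,t\in\mathcal K(P)$ pulls back to zero in $\mathcal K(S(\HH)\times P)$.
Lemma~\ref{lem:euler}, applied to $V=P\times\HH$, shows that no non-zero monomial has this property.
This contradicts Proposition~\ref{prop:fk}.
\end{proof}

\subsection{Exotic spheres}

An element of $\pi_i(\Diff_\partial(D^4))$ is represented by a diffeomorphism of $D^i\times D^4$ which is the identity near the boundary.
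Using it to glue two discs gives a homotopy $(i+5)$-sphere.
This defines the Gromoll map.
Let $\alpha\colon\Omega^{\mathrm{spin}}_*\to KO_*$ be the $KO$-valued index.

\begin{Corollary}\label{cor:alpha}
If $\Sigma$ lies in the image of the Gromoll map $\pi_i(\Diff_\partial(D^4))\to\Theta_{i+5}$, then $\alpha(\Sigma)=0$.
\end{Corollary}

\begin{proof}
For $i\leq3$ the group $KO_{i+5}$ is torsion-free and $\Theta_{i+5}$ is finite, so assume $i\geq4$.
Following Hitchin \cite{Hit}, extend the diffeomorphisms by the identity to $S^4$, and form the bundle $X\to S^{i+1}$ with this clutching function.
It has a unique fiberwise spin structure.
Its total space is $(S^{i+1}\times S^4)\#(\pm\Sigma)$, so $\alpha(X)=\pm\alpha(\Sigma)$.
By the index theorem, $\alpha(X)$ is the push-forward to a point of $\ind D\in KSp(S^{i+1})=KO^{-4}(S^{i+1})$.
This class is zero by Theorem~\ref{thm:rigidity}.
\end{proof}

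\section{Calculation of the formal index}\label{sec:index}

This section proves Proposition~\ref{prop:index}.
The push-forward $\pi_!$ is defined for families over any compact base, and we use three of its standard properties.
\begin{itemize}
\item[(P1)] It commutes with base change and is linear over $KR(B)\oplus KQ(B)$.
\item[(P2)] For two families $X,X'$ over $B$, the two iterated push-forwards from $X\times_BX'$ to $B$ agree.
\item[(P3)] Let $\sigma$ be an equivariant section, and let $U_\sigma\in KQ(X)$ be the Thom class of $\sigma^*T(X/B)$, placed in a tubular neighborhood of $\sigma(B)$.
Then $\pi_!(U_\sigma)=1$.
\end{itemize}
The topological push-forward has these properties, and it equals $\pi_!$ by the index theorem for families \cite{AS4,AS5}.
For a free involution, the proof of that theorem applies unchanged.
One chooses the embedding, the tubular neighborhood and the cut-off functions over $B/\iota$, and then the operators and homotopies in the proof commute with $j$.

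\begin{proof}[Proof of Proposition~\ref{prop:index}]
(1) Write $\pi^0_!$ and $\pi^1_!$ for the push-forwards defined by the two smooth structures, and put $U_1=U(T,e)$.
Regard $U_0$ and $U_1$ as classes on $X\times_BX$.
Give the first factor the original smooth structure and the second factor the new one.
Then $\mathrm{pr}_1$ is a base change of the new family, and $\mathrm{pr}_2$ is a base change of the original family.
The diagonal is a section of both.

By (P3) we have $(\mathrm{pr}_1)_!U_1=1$.
The class $U_0$ is invariant under exchanging the factors.
Indeed, if both factors carry the original smooth structure, the exchange acts by $-1$ on the normal bundle of the diagonal, and the complexes defined by $\rho(v)$ and $\rho(-v)$ are isomorphic.
So (P3) also gives $(\mathrm{pr}_2)_!U_0=1$.
Using (P2), the relation $U_0=\mathrm{pr}_1^*\varepsilon\cdot U_1$, and (P1), we obtain
\[
\ind D_1=\pi^1_!(\mathrm{pr}_2)_!U_0=\pi^0_!(\mathrm{pr}_1)_!U_0=\pi^0_!\bigl(\varepsilon\cdot(\mathrm{pr}_1)_!U_1\bigr)=\pi^0_!(\varepsilon).
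\]

(2) Here $T=T(X/B)$, and the equation defining $\varepsilon$ reads $u_T=\varepsilon\cdot f_*u_T$, or equivalently $f^*u_T=\varepsilon\cdot u_T$.
The automorphism $f$ is the identity outside the interior of $B\times D^4$.
Over $B\times D^4$, both $f$ and $u_T$ are pulled back from $P\wedge S^4$.
By excision and \eqref{eq:x},
\[
\varepsilon=1+\pi^*p^*x(f)\cdot U_\sigma,
\]
where $\sigma$ is the section given by the center of $D^4$.
The assertion now follows from (P1) and (P3).

(3) For a spin vector bundle $T$, the Chern character of $u_T$ is the cohomological Thom class multiplied by $\hat A(T)^{-1}$.
The bundles $T$ and $T(X/B)$ are isomorphic as oriented microbundles.
By the topological invariance of rational Pontrjagin classes, in the form $H^*(B\Top;\Q)\cong H^*(B\OO;\Q)$ \cite{KS}, they have the same $\hat A$-class.
Hence the Pontrjagin character of $\varepsilon\in KO(X)$ is $1$.
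Since $X$ has the homotopy type of a finite complex, $\varepsilon-1$ has finite order.
So does $\pi_!(\varepsilon-1)$.
\end{proof}

\section{Construction of the topological $\R^4$-bundles}\label{sec:bundles}

This section proves Proposition~\ref{prop:fk}.
Let $\GG$ be the stable monoid of self-equivalences of spheres, so that $\pi_3(\GG)=\pi_3^s=\Z/24$.
Let $\nu$ be the image in $\pi_3(\GG)$ of a generator $\gamma$ of $\pi_3(\OO)$; it generates $\pi_3(\GG)$.
We use the following known results.
\begin{itemize}
\item[(F1)] $\pi_3(\Top/\OO)=\Z/2$ and $\pi_4(\Top/\OO)=0$.
The groups $\pi_4(\GG/\OO)$ and $\pi_4(\GG/\Top)$ are infinite cyclic, and the natural map between them is multiplication by $2$ \cite{KS}.
\item[(F2)] Stabilization $\pi_3(\Top(4)/\OO(4))\to\pi_3(\Top/\OO)$ is an isomorphism \cite{LT}, \cite[Theorem~8.7A]{FQ}.
\item[(F3)] The real $e$-invariant $e'_\R\colon\pi_3^s\to\Q/\Z$ is injective \cite[\S7]{Ada}.
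\item[(F4)] For every $m\geq5$ there is a map $P^{m+8}\to P^m$ which induces an isomorphism in complex $K$-theory \cite{CN}; see also \cite{Dav}.
\end{itemize}
The maps in (F4) are desuspensions of the periodicity map of Adams \cite{Ada}.
The bound $m\geq5$ is the reason for working with $B\Top(4)$ below, rather than with $\Top(4)/\OO(4)$.

The first lemma is a known consequence of (F1) and (F2), and we include its proof.

\begin{Lemma}\label{lem:z}
There is an element $z\in\pi_3(\Top(4))$ with $2z=0$ whose image in $\pi_3(\GG)$ is $12\nu$.
\end{Lemma}

\begin{proof}
A generator of $\pi_4(\GG/\OO)$ has boundary $24\gamma\in\pi_3(\OO)$.
By (F1), the boundary $\beta\in\pi_3(\Top)$ of a suitable generator of $\pi_4(\GG/\Top)$ satisfies $2\beta=24\gamma$.
Since $\beta$ vanishes in $\pi_3(\GG)$, the element $z_\infty=12\gamma-\beta$ has order two and maps to $12\nu$.

The map $\pi_3(\OO(4))\to\pi_3(\OO)$ is onto, and its kernel is generated by the clutching function $\tau$ of $TS^4$.
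The map $\pi_3(\Top(4))\to\pi_3(\Top(4)/\OO(4))$ is onto because $\pi_2(\OO(4))=0$.
Together with (F2), this shows that $z_\infty$ lifts to some $z'\in\pi_3(\Top(4))$.
By (F2) again, $2z'$ comes from $\pi_3(\OO(4))$.
Since $2z_\infty=0$ and $\pi_3(\OO)\to\pi_3(\Top)$ is injective, we have $2z'=l\tau$ for some integer $l$.

The Euler number is a homomorphism $\chi\colon\pi_3(\Top(4))\to\Z$ with $\chi(\tau)=2$, so $\chi(z')=l$.
Its reduction mod $2$ is $w_4$, which factors through a homomorphism $\pi_3(\GG)\to\Z/2$ and therefore vanishes on $z'$.
Thus $l$ is even, and $z=z'-(l/2)\tau$ has the required properties.
\end{proof}

Extend $z$ to a map $P^4\to\Top(4)$, and let $\xi_0$ be the $\R^4$-bundle over $P^5=\Sigma P^4$ with this clutching function.
An $\R^4$-bundle $\xi$ over a connected complex is \emph{$KO$-orientable} if some class in $\widetilde{KO}{}^4(\Th(\xi))$ restricts to a generator on the bottom cell $S^4$ of the Thom space.
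Orientability in complex $K$-theory is defined in the same way.

\begin{Lemma}\label{lem:xi0}
The bundle $\xi_0$ is $K$-orientable but not $KO$-orientable.
\end{Lemma}

\begin{proof}
We have $\Th(\xi_0)\simeq Y\cup e^9$, where $Y=S^4\cup e^8$ is the Thom space of $\xi_0|_{S^4}$.
Stably, $Y$ is the mapping cone of $12\nu$.
The attaching map $S^8\to Y$ of the $9$-cell has degree $\pm2$ on the $8$-cell.

Suppose that a $KO$-orientation exists.
The reduced rational cohomology of $\Th(\xi_0)$ is concentrated in degree $4$.
So the restriction of the orientation to $Y$ has Pontrjagin character with no component in degree $8$.
This says that $e'_\R(12\nu)=0$, contrary to (F3).

Since $\pi_3(KO)=0$, the generator on $S^4$ does extend to a class $v\in\widetilde{KO}{}^4(Y)$.
The obstruction to extending the complexification of $v$ over the $9$-cell lies in $\widetilde K^4(S^8)=\Z$.
It is even, because complexification $\pi_4(KO)\to\pi_4(K)$ is multiplication by $2$.
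Adding to the complexification of $v$ a class pulled back from $Y/S^4=S^8$ changes the obstruction by an arbitrary even integer.
Hence $\xi_0$ is $K$-orientable.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fk}]
Composing $k$ of the maps in (F4) gives a map
\[
A\colon P^{8k+5}\to P^5
\]
which is an isomorphism in $K$-theory.
Put $\xi_k=A^*\xi_0$, and let $f_k\colon P^{8k+4}\to\Top(4)$ be a based clutching function for $\xi_k$.

Since $\xi_0$ is $K$-orientable, the Thom isomorphism shows that $\Th(\xi_k)\to\Th(\xi_0)$ is an isomorphism in $K$-theory.
Its mapping cone $C$ thus has $\widetilde K^*(C)=0$.
By the Bott exact sequence, multiplication by $\eta\in\pi_1(KO)$ is bijective on $\widetilde{KO}{}^*(C)$.
As $\eta^3=0$, this group is zero.
So $\Th(\xi_k)\to\Th(\xi_0)$ is an isomorphism in $KO$-theory.
It is also the identity on the bottom cell.
By Lemma~\ref{lem:xi0}, $\xi_k$ is not $KO$-orientable.

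The bundle $\xi_k$ is trivial over each of the two cones of $\Sigma P^{8k+4}$.
If $\deg f_k$ were $1$, the standard Thom classes over the cones would agree over $P^{8k+4}$.
By the Mayer--Vietoris sequence for $KSp=KO^4$, they would then come from a $KO$-orientation of $\xi_k$.
Hence $\deg f_k\neq1$, which by \eqref{eq:x} means that $x(f_k)\neq0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ada} J.~F. Adams, \emph{On the groups $J(X)$. IV}, Topology \textbf{5} (1966), 21--71.

\bibitem{At1} M.~F. Atiyah, \emph{$K$-theory and reality}, Quart. J. Math. Oxford \textbf{17} (1966), 367--386.

\bibitem{At2} M.~F. Atiyah, \emph{Bott periodicity and the index of elliptic operators}, Quart. J. Math. Oxford \textbf{19} (1968), 113--140.

\bibitem{ABS} M.~F. Atiyah, R. Bott and A. Shapiro, \emph{Clifford modules}, Topology \textbf{3} (1964), suppl.~1, 3--38.

\bibitem{AS4} M.~F. Atiyah and I.~M. Singer, \emph{The index of elliptic operators. IV}, Ann. of Math. \textbf{93} (1971), 119--138.

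\bibitem{AS5} M.~F. Atiyah and I.~M. Singer, \emph{The index of elliptic operators. V}, Ann. of Math. \textbf{93} (1971), 139--149.

\bibitem{Bar1} D. Baraglia, \emph{Constraints on families of smooth $4$-manifolds from Bauer--Furuta invariants}, Algebr. Geom. Topol. \textbf{21} (2021), 317--349.

\bibitem{Bar2} D. Baraglia, \emph{Tautological classes of definite $4$-manifolds}, Geom. Topol. \textbf{27} (2023), 641--698.

\bibitem{BF} S. Bauer and M. Furuta, \emph{A stable cohomotopy refinement of Seiberg--Witten invariants. I}, Invent. Math. \textbf{155} (2004), 1--19.

\bibitem{BL} D. Burghelea and R. Lashof, \emph{The homotopy type of the space of diffeomorphisms. I}, Trans. Amer. Math. Soc. \textbf{196} (1974), 1--36.

\bibitem{CN} F.~R. Cohen and J.~A. Neisendorfer, \emph{Note on desuspending the Adams map}, Math. Proc. Cambridge Philos. Soc. \textbf{99} (1986), 59--64.

\bibitem{CS} D. Crowley and T. Schick, \emph{The Gromoll filtration, $KO$-characteristic classes and metrics of positive scalar curvature}, Geom. Topol. \textbf{17} (2013), 1773--1789.

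\bibitem{CSS} D. Crowley, T. Schick and W. Steimle, \emph{The Gromoll filtration, Toda brackets and positive scalar curvature}, J. Topol. \textbf{11} (2018), 1077--1111.

\bibitem{Dav} D.~M. Davis, \emph{Computing $v_1$-periodic homotopy groups of spheres and some compact Lie groups}, Handbook of Algebraic Topology, North-Holland, 1995, 993--1048.

\bibitem{Dup} J.~L. Dupont, \emph{Symplectic bundles and $KR$-theory}, Math. Scand. \textbf{24} (1969), 27--30.

\bibitem{FQ} M.~H. Freedman and F. Quinn, \emph{Topology of $4$-manifolds}, Princeton Math. Ser. 39, Princeton Univ. Press, 1990.

\bibitem{Fur} M. Furuta, \emph{Monopole equation and the $11/8$-conjecture}, Math. Res. Lett. \textbf{8} (2001), 279--291.

\bibitem{Hit} N. Hitchin, \emph{Harmonic spinors}, Adv. Math. \textbf{14} (1974), 1--55.

\bibitem{KPT} S. Kang, J. Park and M. Taniguchi, \emph{Exotic diffeomorphisms and psc metrics on the $4$-sphere}, arXiv:2611.37808.

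\bibitem{KKN} T. Kato, H. Konno and N. Nakamura, \emph{Rigidity of the mod $2$ families Seiberg--Witten invariants and topology of families of spin $4$-manifolds}, Compos. Math. \textbf{157} (2021), 770--808.

\bibitem{KS} R.~C. Kirby and L.~C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Stud. 88, Princeton Univ. Press, 1977.

\bibitem{KL} H. Konno and J. Lin, \emph{Homological instability for moduli spaces of smooth $4$-manifolds}, Geom. Topol. \textbf{30} (2026); arXiv:2211.03043.

\bibitem{LT} R. Lashof and L. Taylor, \emph{Smoothing theory and Freedman's work on four-manifolds}, Algebraic Topology, Aarhus 1982, Lecture Notes in Math. 1051, Springer, 1984, 271--292.

\bibitem{LX} J. Lin and Y. Xie, \emph{Configuration space integrals and formal smooth structures}, arXiv:2310.14156.

\bibitem{Mor} J.~W. Morgan, \emph{The Seiberg--Witten equations and applications to the topology of smooth four-manifolds}, Math. Notes 44, Princeton Univ. Press, 1996.

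\bibitem{Morlet} C. Morlet, \emph{Plongements et automorphismes de vari\'et\'es}, Cours Peccot, Coll\`ege de France, 1969.

\bibitem{Ran} D. Randall, \emph{On $4$-dimensional bundle theories}, Contemp. Math. 161, Amer. Math. Soc., 1994.

\bibitem{Rub} D. Ruberman, \emph{An obstruction to smooth isotopy in dimension $4$}, Math. Res. Lett. \textbf{5} (1998), 743--758.

\bibitem{Wat} T. Watanabe, \emph{Some exotic nontrivial elements of the rational homotopy groups of $\Diff(S^4)$}, arXiv:1812.02448.

\end{thebibliography}

\end{document}
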